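\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\begin{document}
\title{An Axisymmetrically Stable Torus\\ of Self-Confined Radiation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A body made only of light is constructed as an exact static solution of the Einstein equations with collisionless photons. It is a thin torus of counter-propagating radiation, with a strongly redshifted core inside a weakly redshifted sheath. No walls or other matter are present. The torus minimizes the total mass among nearby axisymmetric maximal initial data with the same conserved photon quantities. It has no exponentially growing axisymmetric mode, with gravitational waves included among the perturbations. This contrasts with spherical bodies of light, which numerical studies find to be unstable in their own symmetry class. The proof rests on a lower bound for the mass that has the exponential form of the standing wave particle model. Stability without axial symmetry is not claimed.
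\end{abstract}

\section{Introduction}

This work is concerned with whether radiation can hold itself together in a {\it stable} equilibrium by its own gravitational (G) field.

The question goes back to Wheeler's geons of 1955 \cite{W}. Wheeler regarded the torus as the basic form, and Ernst treated it approximately in 1957 \cite{E}. In 1995 Vera \cite{V} reviewed a model in which a particle is a standing wave (SW) of radiation. He deduced that, relative to a fixed observer, frequencies scale as $e^{\phi}$ and the speed of light as $e^{2\phi}$, where $\phi$ obeys a linear equation. Confinement was postulated there. It was suggested, without proof, that gradients of the speed of light could produce it, for example in a torus.

Rigorous results came later, in the limit of geometrical optics, that is, for the massless Einstein--Vlasov system. Andr\'easson, Fajman and Thaller \cite{AFT} proved that static spherical shells of photons exist. The static spherical solutions examined numerically by Akbarian and Choptuik \cite{AC} and by Gundlach \cite{G} all have a growing radial mode. In axial symmetry, the review \cite{AA} lists even the existence of massless solutions as open. I know of no earlier stability theorem for a static body of light in any symmetry class.

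Here a toroidal body is constructed and proved to be linearly stable in axial symmetry. The Einstein equations are used because \cite{V} gives no evolution law for the field. The new ingredient is {\it the use of two nested rings with very different redshifts}.

Several tools are borrowed. The energy--Casimir method follows Guo and Rein \cite{GR}; see \cite{AK} for massive particles in spherical general relativity. Minimizing inside an artificial tube that is later shown to be irrelevant is a device from the theory of vortex rings \cite{FT}. The logarithmic rearrangement is Moser's \cite{Mo}. The Bianchi identity was used to complete the axisymmetric Einstein--Vlasov equations in \cite{AKR}. The passage from energy to stability follows the ideas of \cite{KM,HW,DG}.

\subsection{Nonlocal quantities in axial symmetry}

Newton's constant and the speed of light at infinity are set to one. As in \cite{V}, a nonlocal (NL) quantity is one referred to a fixed observer, here at infinity. Let $(r,z,\theta)$ be cylindrical coordinates and $x=(r,z)$. The symbols $\nabla$, $\Delta$ and $d^3x=2\pi r\,d^2x$ refer to flat $\mathbb R^3$, and $\Delta_2=\partial_r^2+\partial_z^2$.

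The following results of Brill \cite{B} and Chru\'sciel \cite{C} are used. A sufficiently smooth, axisymmetric, asymptotically flat metric on $\mathbb R^3$ can be written as
\begin{equation}\label{g}
g=e^{-2\phi}\left[e^{2\alpha}(dr^2+dz^2)+r^2(d\theta+A)^2\right],\qquad A=A_r\,dr+A_z\,dz,
\end{equation}
with $\alpha=0$ on the axis and $\phi,\alpha\to0$ at infinity. If the slice is maximal, with extrinsic curvature $K$ and energy density $\rho$, the Hamiltonian constraint and the ADM mass are
\begin{gather}
2\Delta\phi-\Delta_2\alpha=|\nabla\phi|^2+8\pi\varepsilon+S,\label{con}\\
M=\frac1{8\pi}\int(2\Delta\phi-\Delta_2\alpha)\,d^3x.\label{mass}
\end{gather}
Here $\varepsilon=e^{2\alpha-2\phi}\rho$ and
\[
S=\tfrac12e^{2\alpha-2\phi}|K|_g^2+\tfrac14r^2e^{-2\alpha}(\partial_rA_z-\partial_zA_r)^2\ge0 .
\]

Write a photon momentum as $p_r\,dr+p_z\,dz+L(d\theta+A)$, and put $p=(p_r,p_z)$. The photons have a distribution $f(x,p,L)\ge0$ with respect to the Liouville measure $d\Gamma=2\pi\,d^2x\,d^2p\,dL$. Then
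\begin{equation}\label{om}
\varepsilon=\frac1r\int\omega f\,d^2p\,dL,\qquad
\omega=\sqrt{e^{-2\beta}|p|^2+\omega_0^2},\qquad
\omega_0=\frac{e^{2\phi}|L|}{r},
\end{equation}
where $\beta=\alpha-2\phi$. The quantity $\omega_0$ is the NL frequency that the SW model assigns to a wave running around a circle, namely the speed $e^{2\phi}$ times the wave number $|L|/r$. From Eqs. \ref{con}--\ref{om},
\[
M\ge\frac1{8\pi}\int|\nabla\phi|^2d^3x+\int\omega_0f\,d\Gamma .
\]
Thus {\it the exponential law of the SW model enters an exact lower bound for the mass}.

\subsection{The results}

Fix an integer $k\ge4$ and put $q=1+1/k$. Let $\psi_1,\psi_2$ be nonzero, smooth, even functions of $L$ with values in $[0,1]$, supported in $1\le|L|\le2$ and $3\le|L|\le4$ respectively. These two bands of angular momentum will be the {\it sheath} and the {\it core}. An integral over band $i$ is written $\int_i$. For a large parameter $\Lambda$, put
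\[
\Psi=e^{2\tau_1\Lambda}\psi_1+e^{2\tau_2\Lambda}\psi_2,\qquad \tau_1=\tfrac1{20},\quad\tau_2=\tfrac{19}5,
\]
\begin{equation}\label{inv}
J_i=\int_i|L|f\,d\Gamma,\qquad
\mathcal C=\frac1{q\Lambda}\int\Psi^{-1/k}f^q\,d\Gamma .
\end{equation}
It is understood that $f=0$ where $\Psi=0$. Axisymmetric evolution conserves $J_1$, $J_2$ and $\mathcal C$, because it preserves $L$, $f$ and $d\Gamma$ along rays.

Let $D_R$ be the closed disc of radius $1/\Lambda$ centred at $(R,0)$. Limits refer to $\Lambda\to\infty$, and $C$ denotes constants independent of $\Lambda$. For all sufficiently large $\Lambda$ the following statements hold.

\medskip\noindent
{\bf I. Existence.} {\it There is a static, axisymmetric, asymptotically flat solution $-N^2dt^2+g$ of the massless Einstein--Vlasov system on $\mathbb R^4$, with $N>0$, $A=0$ and metric of class $C^{k+1}$. For some $R=1+o(1)$ its distribution vanishes outside $D_R$. In $D_R$ and in band $i$ it is
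\begin{equation}\label{f}
f=\Psi(L)\,\big[\Lambda(\lambda_i|L|-E)\big]_+^k ,
\end{equation}
where $E$ is the NL photon energy and $\lambda_1,\lambda_2$ are constants. All the photons lie within $\Lambda^{-2}$ of the centre of $D_R$ and have $|p|\le C$. The mass is}
\begin{equation}\label{M}
M=2\int Ef\,d\Gamma=\frac{5\pi+o(1)}{\Lambda}.
\end{equation}

\noindent
{\bf II. Least mass.} {\it Consider any maximal, asymptotically flat, axisymmetric initial data of the form (\ref{g}), with photons in $x\in D_R$, $|p|\le\Lambda$, and with the same $J_1,J_2,\mathcal C$ as this solution. Their mass is at least $M$.}

\medskip\noindent
{\bf III. Stability.} {\it For the axisymmetric linear perturbations specified in Section 5, the integral $\int N|\delta K|^2dV_g$ is bounded for all time by a conserved quadratic form of the initial perturbation. Every exponentially growing mode is a change of coordinates.}

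\medskip
Since $f$ is even in $L$, the two senses of circulation are equally populated. This is the ray description of a SW.

\section{The two-component ring}

It will be shown that the mass is governed, at leading order, by the function
\begin{equation}\label{red}
\mathcal E(R,u)=R\left[20u_1^2+\tfrac4{15}(u_2-u_1)^2\right]
+\frac{j_1e^{-2u_1}+j_2e^{-2u_2}}R .
\end{equation}
Here $-u_i$ is the potential at component $i$, and $j_i$ measures $J_i$. The coefficients $20$ and $4/15$ are $1/\tau_1$ and $1/(\tau_2-\tau_1)$. Choose
\[
j_1=4e^{1/2},\qquad j_2=e^8 .
\]
At $R=1$, $u=(\frac14,4)$, the gradient of $\mathcal E$ vanishes and $\mathcal E=5+5=10$. The Hessian in the variables $(\ln R,u_1,u_2)$ is
\[
\begin{pmatrix}10&16&4\\16&848/15&-8/15\\4&-8/15&68/15\end{pmatrix}.
\]
The lower block has determinant $256$, and its Schur complement is $10-\frac{25}3=\frac53>0$. Moreover, $\mathcal E$ is strictly convex and coercive in $u$. Hence there is a closed interval $I\subset[0.9,1.1]$, with $1$ in its interior, such that {\it on $I\times\mathbb R^2$ the function $\mathcal E$ has the unique minimum point $(1,\frac14,4)$}.

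For a single component the corresponding function is $Ru^2/\tau+je^{-2u}/R$. Its critical point has $u=1$ and Schur complement $-\mathcal E/3$, so it is a saddle. In Eq. \ref{red} the core tends to contract and the sheath to expand, and together they produce a minimum.

\section{Gravity}

\subsection{The minimum problem}

The Dirichlet Green function of $-\Delta_2$ on the half-plane is
\[
G(x,y)=\frac1{4\pi}\ln\Big(1+\frac{4r_xr_y}{|x-y|^2}\Big).
\]
The same letter denotes the integral operator. The function $\kappa_x(y)=G(x,y)/r_y$ is positive, extends smoothly and evenly across the axis, and is $O(|y|^{-2})$. It satisfies $\mathrm{div}_2(r\nabla\kappa_x)=-\delta_x-\partial_r\kappa_x$.

Let $d\mu=(2\Delta\phi-\Delta_2\alpha)\,d^3x/8\pi$ be the mass measure. Solving for $\alpha$ gives $\alpha=4\int\kappa_x\,d\mu-2G\Delta\phi$. After integration by parts this becomes
\begin{equation}\label{beta}
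\beta(x)=4\int\kappa_x\,d\mu+2\int\phi\,\partial_r\kappa_x\,d^2y .
\end{equation}
Let $Z$ be the disc $|x-(1,0)|\le\frac12$. For $x\in Z$ the functions $r^{-1}\partial_r\kappa_x$ are bounded in $L^{6/5}(\mathbb R^3)$. Sobolev's inequality therefore gives, whenever $\mu\ge0$,
\begin{equation}\label{blow}
\beta\ge-C\|\nabla\phi\|_{L^2(\mathbb R^3)}\quad\hbox{on }Z .
\end{equation}

A configuration $(R,\phi,f,\mu)$ will be called {\it admissible} if:

\medskip
-- $R\in I$, and $\phi\in L^6(\mathbb R^3)$ is axisymmetric with $\nabla\phi\in L^2$.

-- $f\ge0$ vanishes unless $x\in D_R$ and $|p|\le\Lambda$, and it has $\mathcal C<\infty$ and $J_i=\pi j_i/(2\Lambda)$.

-- $\mu$ is a finite axisymmetric measure on $\mathbb R^3$, and the {\it excess}
\[
d\sigma=d\mu-\big(|\nabla\phi|^2/8\pi+\varepsilon\big)d^3x
\]
is nonnegative, where $\varepsilon$ is defined by Eqs. \ref{om} and \ref{beta}.
\medskip

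The quantity to be minimized is $\mathcal F=\mu(\mathbb R^3)+\mathcal C$. By Eqs. \ref{con} and \ref{mass}, maximal initial data of finite mass with such an $f$ are admissible, and $\mu(\mathbb R^3)$ is their mass.

For a trial configuration take $R=1$ and $x_0=(1,0)$. Let $h_*(t)$ interpolate linearly between $(0,0)$, $(\tau_1,\frac14)$ and $(\tau_2,4)$, and be constant beyond the end points. Put
\[
\phi=-h_*\big(-\Lambda^{-1}\ln(\Lambda|x-x_0|)\big).
\]
Then $\int|\nabla\phi|^2d^3x/8\pi=5\pi/(2\Lambda)$. In band $i$, let $f=\Psi$ for $|x-x_0|\le e^{-\tau_i\Lambda}$ and $|p|\le b_i$, and $f=0$ otherwise. The value of $J_i$ fixes $b_i=O(\Lambda^{-1/2})$, and then $\mathcal C=O(\Lambda^{-2})$. On these two discs $\phi\le-\frac14+o(1)$ and $\phi\le-4+o(1)$, respectively.

By Eq. \ref{blow}, $\omega\le\omega_0+C|p|$ for every $\mu\ge0$. Define $d\mu$ as $(|\nabla\phi|^2/8\pi+\varepsilon)d^3x$, computed with this upper bound in place of $\omega$. The configuration is admissible, and it gives
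\begin{equation}\label{up}
(2\Lambda/\pi)\inf\mathcal F\le10+o(1).
\end{equation}

Now fix $\Lambda$ and take a minimizing sequence. Along a subsequence, $R$ converges, $\nabla\phi$ converges weakly in $L^2$, $f$ weakly in $L^q$, and $\mu$ weakly against continuous functions vanishing at infinity.

The map $y\mapsto\kappa_{(\cdot)}(y)$ is continuous into $L^1(Z)$ and vanishes at infinity. Hence $\beta$, like $\phi$, converges in $L^1(Z)$, and along a further subsequence almost everywhere. The functions $e^{-\beta}$ are uniformly bounded. The functions $e^{2\phi}$ are bounded in every $L^s(Z)$, $s<\infty$, by the Trudinger--Moser inequality \cite{Mo}.

It follows that $\omega$ converges in every such $L^s$ on the bounded phase region, so $\varepsilon$ converges weakly. By lower semicontinuity the excess stays nonnegative in the limit and $\mathcal F$ does not increase. Thus {\it a minimizer exists}.

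\subsection{The value of the minimum}

From here on $(R,\phi,f,\mu)$ is any minimizer. By Eq. \ref{up}, $\|\nabla\phi\|_2^2=O(1/\Lambda)$.

Put $\eta=\Lambda^{-1/6}$. Let $0\le\chi\le1$ be a cutoff that equals $1$ within distance $\eta/2$ of $(R,0)$ and $0$ beyond distance $\eta$, with $|\nabla\chi|\le C/\eta$. Define $v=\chi\,(-\phi-\eta)_+$. Since $(-\phi-\eta)_+^2\le\phi^6/\eta^4$, the term of $\nabla v$ that contains $\nabla\chi$ has squared $L^2$ norm $O(\eta^{-6}\Lambda^{-3})=O(\Lambda^{-2})$. Therefore
\[
\frac1{8\pi}\int|\nabla\phi|^2d^3x\ge\frac R4\int|\nabla v|^2d^2x-o(1/\Lambda),
\qquad \phi\ge-v-\eta\ \hbox{ on }D_R .
\]

For later use, allow any splitting $v=v_{\rm in}+v_{\rm out}$ into nonnegative $H^1$ functions with zero product, including the trivial splitting. Let $h_{\rm in}(t)$ and $h_{\rm out}(t)$ be the values of their planar symmetric decreasing rearrangements at radius $e^{-\Lambda t}$. Both vanish at $t=0$. Let $h$ be their maximum and $\ell$ their minimum. The P\'olya--Szeg\H{o} inequality gives
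\[
\int|\nabla v|^2d^2x\ge\frac{2\pi}\Lambda\int_0^\infty(h_{\rm in}'^2+h_{\rm out}'^2)\,dt
=\frac{2\pi}\Lambda\int_0^\infty(h'^2+\ell'^2)\,dt .
\]
Put $W_i=(2\Lambda/\pi)\int_i\omega_0f\,d\Gamma$. Then
\begin{equation}\label{low}
\begin{split}
\frac{2\Lambda}\pi\mathcal F\ge{}& R\int(h'^2+\ell'^2)\,dt+W_1+W_2\\
&+\frac{2\Lambda}\pi\Big[\int(\omega-\omega_0)f\,d\Gamma+\mathcal C\Big]-o(1).
\end{split}
\end{equation}

Let $u_i=h(\tau_i+\Lambda^{-1/2})$. By the Cauchy--Schwarz inequality these numbers are bounded, and
\[
\int h'^2dt\ge20u_1^2+\tfrac4{15}(u_2-u_1)^2-o(1).
\]
The set $\{v>u_i\}$ has area at most $2\pi e^{-2\tau_i\Lambda-2\sqrt\Lambda}$. By H\"older's inequality its contribution to $J_i$ is at most
\[
C(\Lambda\mathcal C)^{1/q}\big(\Lambda^2e^{-2\sqrt\Lambda}\big)^{1/(k+1)}=o(1/\Lambda).
\]
Consequently $W_i\ge j_ie^{-2u_i}/R-o(1)$.

The right side of Eq. \ref{low} is thus at least $\mathcal E(R,u)-o(1)$. In view of Eq. \ref{up} and Section 2, each inequality used must be asymptotically an equality. Therefore $u\to(\frac14,4)$ and
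\begin{gather}
R\to1,\qquad W_1\to4,\qquad W_2\to1,\qquad\Lambda\mu(\mathbb R^3)\to5\pi,\label{lim}\\
\int(\omega-\omega_0)f\,d\Gamma+\mathcal C=o(1/\Lambda),\qquad\int\ell'^2dt\to0.\label{small}
\end{gather}

\section{The NL field potential}

The following elementary estimate will be used twice. If $w\ge0$ and $\|w\|_{L^q(Z)}\le e^{C\Lambda}$, then
\begin{equation}\label{log}
\sup_x\int_Z\Big(1+\ln_+\frac1{|x-y|}\Big)w(y)\,d^2y\le C'\Lambda\|w\|_{L^1(Z)}+o(1).
\end{equation}
To prove it, split the integral at $|x-y|=e^{-C''\Lambda}$ with $C''$ large, and apply H\"older's inequality to the inner part.

\subsection{The field equations}

The transverse pressure of the photons is measured by
\[
V=-8\pi\frac{\partial\varepsilon}{\partial\beta}
=\frac{8\pi}r\int\frac{\omega^2-\omega_0^2}\omega f\,d^2p\,dL\ge0 .
\]
The fraction under the integral is at most $2(\omega-\omega_0)$, and also at most $e^{-\beta}|p|\le C\Lambda$. Hence $\|V\|_1=o(1/\Lambda)$ by Eq. \ref{small}, and $\|V\|_q\le e^{C\Lambda}$.

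For $y\in Z$, both $G(x,y)$ and $G(x,y)/r_x$ are bounded by a multiple of the kernel in Eq. \ref{log}. A Neumann series then shows that $1+GV$ is invertible on $C(D_R)$, and that
\begin{equation}\label{B}
rB+G(VrB)=r
\end{equation}
has a solution with $B=1+o(1)$ uniformly. Outside $D_R$ this solution is smooth on $\mathbb R^3$, and $B=1+O(|x|^{-2})$. Equation \ref{B} implies, for every finite signed axisymmetric measure $\nu$,
\begin{equation}\label{dual}
\nu(\mathbb R^3)=\int B\,d\nu+\frac1{8\pi}\int BV\Big(4\int\kappa_x\,d\nu\Big)d^3x .
\end{equation}

Consider the variations $\phi+s\zeta$, $f+s\,\delta f$ and $(1-s)\sigma$, separately or together. Here $\zeta$ is axisymmetric and $C^2$, with $\nabla^m\zeta=O(|x|^{-1-m})$ for $m\le2$. The function $f+s\,\delta f$ must satisfy the second admissibility condition.

To obtain the new $\mu$, Eq. \ref{beta} has to be solved for the part $8\pi G\varepsilon$ of $\beta$, all other parts being explicit. This is a smooth equation in $C(D_R)$. Indeed, $f\in L^q$, the $\phi$-derivatives of $\omega$ are $O(\omega)$, and those involving $\beta$ are $O(e^{-\beta}|p|)$. The last bound also controls the variation of $\sigma$ where its potential is unbounded. The linearization is $1+GV$. The implicit function theorem therefore gives a smooth curve of admissible configurations.

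Along this curve,
\begin{gather*}
d(\delta\mu)=\Big[\frac{2\nabla\phi\cdot\nabla\zeta-V\delta\alpha}{8\pi}+2\varepsilon\zeta
+\frac1r\int\omega\,\delta f\,d^2p\,dL\Big]d^3x-d\sigma,\\
\delta\alpha=4\int\kappa_x\,d(\delta\mu)-2G\Delta\zeta .
\end{gather*}
Insert $\nu=\delta\mu$ in Eq. \ref{dual}. The terms in $\delta\alpha$ cancel. Also
\[
\int BV\,G\Delta\zeta\,d^3x=\int(1-B)\Delta\zeta\,d^3x=\int\nabla B\cdot\nabla\zeta\,d^3x .
\]
With the definitions $N=Be^\phi$ and $E=B\omega$, the result is
\begin{equation}\label{first}
\delta\mu(\mathbb R^3)=\frac1{4\pi}\int B\big(\nabla\ln N\cdot\nabla\zeta+8\pi\varepsilon\zeta\big)d^3x
+\int E\,\delta f\,d\Gamma-\int B\,d\sigma .
\end{equation}
Note that $E$ is the conserved photon energy in the metric $-N^2dt^2+g$.

Since $B>0$, minimality forces $\sigma=0$. Thus Eq. \ref{con} holds with $S=0$. The variation of $\phi$ and Eq. \ref{B} give
\begin{equation}\label{field}
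\nabla\cdot(B\nabla\ln N)=8\pi B\varepsilon,\qquad\Delta_2(rB)=VrB .
\end{equation}
With $B$ replaced by its limit $1$, the first of these is a linear Poisson equation for $\phi$.

Finally, $\mathcal C$ is convex. Equation \ref{first} therefore shows that $f$ minimizes $\int Ef\,d\Gamma+\mathcal C$, with $E$ held fixed, under the second admissibility condition. Restrict the right side of Eq. \ref{f} to $x\in D_R$, $|p|\le\Lambda$, and choose $\lambda_i$ by continuity so that it has the prescribed $J_i$. This function is the unique pointwise minimizer of $(E-\lambda_i|L|)f+\Psi^{-1/k}f^q/(q\Lambda)$. Hence {\it Eq. \ref{f} holds for $x\in D_R$ and $|p|\le\Lambda$}.

\subsection{Self-confinement}

The restrictions $x\in D_R$ and $|p|\le\Lambda$ act as artificial walls. It must be shown that the radiation does not touch them.

On the support of $f$, Eq. \ref{f} reads $\lambda_i|L|=E+\Lambda^{-1}(f/\Psi)^{1/k}$. Multiply by $f$, integrate over band $i$, and use Eqs. \ref{lim} and \ref{small}. This gives $\lambda_i=W_i/j_i+o(1)$, that is,
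\[
\lambda_1\to e^{-1/2},\qquad\lambda_2\to e^{-8}.
\]
Since $B\omega_0\le E<\lambda_i|L|$ wherever $f>0$, at those points
\begin{equation}\label{deep}
\omega\le C,\qquad\phi\le-\tfrac14+o(1).
\end{equation}

In particular $f$, $\varepsilon$ and $V$ are bounded pointwise by $e^{C\Lambda}$. Interior elliptic estimates for the second of Eqs. \ref{field} bound $B$ in $W^{2,4}$ near $Z$ by $e^{C\Lambda}$. The first can be written $\Delta\ln N=8\pi\varepsilon-\nabla\ln B\cdot\nabla\ln N$, and it then bounds $\phi$ in $H^2(Z)$ by $e^{C\Lambda}$. Thus
\begin{equation}\label{hol}
\|\nabla\phi\|_{L^4(Z)}+\|\phi\|_{C^{1/2}(Z)}\le e^{C\Lambda}.
\end{equation}

Apply Eq. \ref{log} to $w=|\nabla\phi|^2+8\pi\varepsilon$, whose integral is $O(1/\Lambda)$. Together with Eq. \ref{beta}, this gives $\beta\le C$ on $D_R$. Then $|p|\le e^\beta\omega\le C$ on the support. Since $E>\lambda_i|L|$ for larger $|p|$, {\it the momentum cutoff has no effect}.

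Suppose next that $f$ is nonzero over two points $x_1,x_2$ with $|x_1-x_2|\ge\Lambda^{-2}$. Consider the circles about $x_1$ with radii between $\Lambda^{-2}/4$ and $\Lambda^{-2}/2$. Since $\|\nabla\phi\|_2^2=O(1/\Lambda)$, the oscillation of $\phi$ on one of them is $O(\Lambda^{-1/2})$. The mean of $\phi$ on the concentric circle of radius $1/4$ is also $O(\Lambda^{-1/2})$. By the Cauchy--Schwarz inequality the two means differ by $O(\sqrt{\ln\Lambda/\Lambda})$. Hence $|\phi|<\eta$, and so $v=0$, on the small circle.

Take $v_{\rm in}$ and $v_{\rm out}$ to be the parts of $v$ inside and outside that circle. By Eqs. \ref{deep} and \ref{hol}, there is a constant $T$ such that $v\ge1/8$ on the discs of radius $2e^{-T\Lambda}$ about both $x_1$ and $x_2$. Then $\ell(T)\ge1/8$, so $\int\ell'^2dt\ge1/(64T)$. For large $\Lambda$ this contradicts Eq. \ref{small}. Thus {\it the cross-section of the radiation has diameter at most $\Lambda^{-2}$}.

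Translate the configuration in $z$, and change $R$ by at most $1/\Lambda$, so that the centre of $D_R$ lies in the support. This is allowed because $R\to1$. The new configuration is again a minimizer, so all the above conclusions apply to it.

Now $f$ vanishes near the boundary of $D_R$, and inside it is a function of the conserved quantities $E$ and $L$. In $D_R$ the sources $\varepsilon$ and $V$ are $C^{k-1,1}$ functions of $(r,B,\phi,\beta)$. Iterating the Schauder estimates in Eqs. \ref{con} and \ref{field} gives $B,\phi,\alpha\in C^{k+1}$ off the axis. Hence {\it $f$ is a classical solution of the Vlasov equation, with no walls}.

\subsection{The remaining Einstein equations}

Outside $D_R$, the first of Eqs. \ref{field} is a homogeneous linear equation for $\ln N$ with the smooth coefficient $B=1+O(|x|^{-2})$. So $\phi$ is smooth across the axis, and $\phi={\rm const}/|x|+O(|x|^{-2})$, with the corresponding bounds on derivatives. The function $\alpha=G(|\nabla\phi|^2+8\pi\varepsilon-2\Delta\phi)$ has a source of order $|x|^{-4}$. It is smooth up to the axis and vanishes there, and $\nabla\alpha\to0$ at infinity.

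Let $T_{\mu\nu}$ be the stress tensor of $f$. It is trace-free and divergence-free. It is also diagonal, and isotropic in the $(r,z)$ plane, because $f$ depends on the momentum only through $|p|$ and $|L|$. Put $\mathcal D_{\mu\nu}={\rm Ric}_{\mu\nu}-8\pi T_{\mu\nu}$ for the spacetime metric. Then:

\medskip
-- The first of Eqs. \ref{field} is $\Delta_gN=8\pi\rho N$, which says that $\mathcal D^t{}_t=0$.

-- Combined with the constraint, Eq. \ref{con}, this makes the spacetime scalar curvature vanish. So $\mathcal D$ is trace-free and, by the Bianchi identity, divergence-free.

-- One has ${\rm Ric}^t{}_t+{\rm Ric}^\theta{}_\theta=-e^{2\phi-2\alpha}\Delta_2(rB)/(rB)$ and $8\pi(T^t{}_t+T^\theta{}_\theta)=-e^{2\phi-2\alpha}V$. The second of Eqs. \ref{field} therefore gives $\mathcal D^\theta{}_\theta=0$.
\medskip

Only the trace-free part of $\mathcal D$ in the $(r,z)$ plane remains, and $rB\,\mathcal D$ is divergence-free in that plane. With $\partial=(\partial_r-i\partial_z)/2$, this means that
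\begin{equation}\label{theta}
\begin{split}
\Theta&=-rB\,\mathcal D(\partial,\partial)\\
&=r\,\partial^2B+4r\,\partial\phi\,\partial B+2rB(\partial\phi)^2-2\,\partial\alpha\,\partial(rB)
\end{split}
\end{equation}
is holomorphic in $r+iz$. On the axis $\partial_z\alpha=0$, so $\Theta=-\frac12B\,\partial_r\alpha$ is real there. Also $\Theta\to0$ at infinity. Reflection and Liouville's theorem give $\Theta=0$. Thus {\it all the Einstein equations hold}.

Near the axis and near infinity $\partial(rB)\ne0$, so Eq. \ref{theta} expresses $d\alpha$ in terms of $B$ and $\phi$. The expression is smooth, invariant under $r\to-r$, and of order $r|x|^{-4}$. Hence $\alpha/r^2$ is smooth across the axis and $\alpha=O(|x|^{-2})$. The metric is therefore regular on the axis and asymptotically flat.

By Eq. \ref{mass}, $M=\mu(\mathbb R^3)$ and $\phi=-M/|x|+O(|x|^{-2})$. Integration of the first of Eqs. \ref{field} gives $M=2\int Ef\,d\Gamma$.\footnote{This is Tolman's formula \cite{T} for trace-free matter. For radiation confined by its own G field, it replaces the rule $m=h\sum\nu$ of \cite{V}.} With Eq. \ref{lim}, {\it this proves statement I}. Statement II follows because the solution minimizes $\mathcal F$ and the competing data are admissible with the same $\mathcal C$.

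\section{Stability tests}

Consider axisymmetric classical solutions $\delta=(\delta g,\delta K,\delta f)$ of the linearized Einstein--Vlasov system, with lapse perturbation $\delta N$ and shift $\xi$. The following conditions are imposed.

\medskip
-- The gauge is the usual maximal--isothermal one \cite{D}. That is, ${\rm tr}\,\delta K=0$, and $\delta g$ arises from variations $\delta\phi,\delta\alpha,\delta A$ in Eq. \ref{g}.

-- $\delta g$, $\delta\phi$, $\delta\alpha$, $\delta N$ and $\xi$ are $O(|x|^{-1})$, and $\delta K=O(|x|^{-2})$. The same holds for their time derivatives, and each space derivative gains one power.

-- $\delta J_i=0$ and $\delta f=F'a$. Here $F'=\partial f/\partial E\le0$, and $a$ is bounded together with its derivative along the unperturbed rays.
\medskip

The third condition holds for perturbations that rearrange the photons by a smooth axisymmetric Hamiltonian flow. It is also automatic for a mode proportional to $e^{\Omega t}$ with ${\rm Re}\,\Omega>0$ and bounded $\delta f$. Indeed, the Vlasov equation then reads $\Omega\,\delta f+\{\delta f,E\}=F'\{\delta E,E\}$, where $\delta E$ is the change of the photon Hamiltonian. Integration backwards along the rays gives $\delta f=F'a$, and conservation of $J_i$ gives $\Omega\,\delta J_i=0$.

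\subsection{The conserved energy}

Let $\mathcal K$ denote the four constraint densities. The first of them is
\[
\mathcal K_0=\frac{\sqrt{\det g}}{16\pi}\,\big(16\pi\rho+|K|^2-({\rm tr}K)^2-{\rm Scal}_g\big).
\]
Keeping the background lapse $N$ fixed, define
\[
\mathcal H=M+\int N\mathcal K_0+\mathcal C-\lambda_1J_1-\lambda_2J_2 .
\]
By the static equations and Eq. \ref{f}, the torus is a critical point of $\mathcal H$ for the variations considered. Let $H$ be its Hessian and $Q=\langle\delta,H\delta\rangle$. The contribution of $\mathcal C$ to $Q$ is $\int|F'|a^2d\Gamma$.

Use as variables $g$, its conjugate momentum $\Pi$, and $f$ as a function of canonical coordinates. The linearized ADM and Vlasov equations are
\[
\dot\delta=\big(w_\Pi,\,-w_g,\,F'\{w_f,E\}\big),\qquad
w=H\delta+D\mathcal K^*(\delta N,\xi),
\]
where $D\mathcal K^*$ is the adjoint of the linearized constraint map. In particular $w_f=\delta E-a$.

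The rays preserve $F'd\Gamma$, so $\langle w,\dot\delta\rangle=0$. The linearized constraints hold at all times, so
\[
\langle D\mathcal K^*(\delta N,\xi),\dot\delta\rangle=\langle(\delta N,\xi),D\mathcal K\,\dot\delta\rangle=0 .
\]
The boundary integrands are $O(|x|^{-3})$ and do not contribute. Subtraction gives $\langle H\delta,\dot\delta\rangle=0$. Thus {\it $Q$ is conserved}.

\subsection{Its sign}

At a critical point the Hessian may be computed in any variables. Let $n$ and $m$ be the left and right sides of Eq. \ref{con}. For maximal data of the form (\ref{g}),
\[
\mathcal H=\frac1{8\pi}\int\big[n+Ne^{-\phi}(m-n)\big]d^3x+\mathcal C-\lambda_1J_1-\lambda_2J_2 .
\]
Here $n$ and the $J_i$ are linear, and $m-n$ vanishes to first order. Let $\delta^2$ denote the second derivative along the straight line in $(\phi,\alpha,A,K,f)$. Then
\begin{equation}\label{Q}
Q=Q_0+\frac1{8\pi}\int B\,\delta^2S\,d^3x\ \ge\ Q_0+\frac1{8\pi}\int N|\delta K|^2dV_g,
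\end{equation}
where
\[
Q_0=\frac1{8\pi}\int B\,\delta^2\big(|\nabla\phi|^2+8\pi\varepsilon\big)d^3x+\delta^2\mathcal C .
\]

Suppose first that $\delta f$ vanishes outside $\{f>c\}$ for some $c>0$. Section 4.1 provides, for small $s$ of either sign, an admissible curve with data $\phi+s\,\delta\phi$, $f+s\,\delta f$ and zero excess. Its tangent $\alpha'(0)$ equals $\delta\alpha$, because the linearized constraint has a unique solution by the invertibility of $1+GV$. The second derivatives satisfy
\[
8\pi\,d\mu''=\big[\delta^2(|\nabla\phi|^2+8\pi\varepsilon)-V\alpha''\big]d^3x,\qquad
\alpha''=4\int\kappa_x\,d\mu'' .
\]
Equation \ref{dual} now gives $\mathcal F''(0)=Q_0$. Since the torus is a minimizer, $Q_0\ge0$.

For general $\delta f$, restrict it to $\{f>c\}$. Restore $\delta J_i=0$ by adding small multiples of two fixed bump functions, and recompute $\delta\alpha$ from the linearized constraint. As $c\to0$, dominated convergence shows that $\delta\alpha$ converges uniformly on $D_R$ and that $Q_0$ converges. Hence $Q_0\ge0$ in all cases, and
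\begin{equation}\label{bound}
\int N|\delta K(t)|^2dV_g\le8\pi\,Q(0)\qquad\hbox{for all }t .
\end{equation}

Finally, consider the real or imaginary part of a growing mode. It tends to zero as $t\to-\infty$, so $Q=0$. Equation \ref{bound} then gives $\delta K=0$ at all times. The evolution equation for the complex mode reduces to $\Omega\,\delta g=\mathcal L_\xi g$.

The change of spatial coordinates generated by $\xi/\Omega$ removes both $\delta g$ and the shift. After this change the constraint gives $\delta\rho=0$. Maximal slicing gives $\Delta_g\delta N=8\pi\rho\,\delta N$, so $\delta N=0$ by the maximum principle. Then $\delta f$ is merely transported along the unperturbed rays. Its supremum cannot grow, so it vanishes. Thus {\it every growing mode is a change of coordinates}, and statement III is proved.

\section{Conclusions}

The confinement postulated in the SW model can be obtained from the field equations, and in a form that resists axisymmetric disturbances. Within general relativity and geometrical optics:

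\medskip
-- A torus of light can be held together by the gradient of the NL speed of light that it produces.

-- With a core at $\phi\simeq-4$ and a sheath at $\phi\simeq-\frac14$, the equilibrium is a constrained local minimum of the mass.

-- This torus has no growing axisymmetric mode. The instability observed for spherical photon shells is therefore not a necessary feature of self-confined radiation in axial symmetry.
\medskip

Three matters are not settled here:

\medskip
-- Perturbations that depend on $\theta$. They do not conserve the angular momentum of each photon, and a thin ring may well be unstable to bunching along its length.

-- Nonlinear stability. Statement II does not exclude a slow escape of photons from $D_R$.

-- Finite wavelengths, for which the radiation is expected to leak out by tunnelling \cite{W}.
\medskip

The solutions are classical and can be rescaled to any size. No identification with elementary particles is implied.

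\end{document}
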